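\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\title{Induced regular subgraphs in sparse graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $k\ge3$ there is a constant $C$ such that every graph with $n\ge 3$ vertices and at least $Cn\log\log n$ edges has an induced $k$-regular subgraph. This is tight up to the value of $C$, and solves a problem of Szemer\'edi from 1975. The proof combines site percolation with a new bound on sunflower-free sets of vectors. As an application of this bound, we derive the Erd\H{o}s--Szemer\'edi sunflower conjecture for every number of petals.
\end{abstract}

\section{Introduction and main results}
A basic question in extremal graph theory asks how many edges force a $k$-regular subgraph. For $k=2$ the answer is the number of vertices, since a graph with that many edges has a cycle. Moreover, a shortest cycle is induced, so asking for an \textit{induced} $2$-regular subgraph costs nothing. For $k\ge3$ neither argument is available, and the induced and non-induced questions have had very different histories.

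The non-induced question was posed by Erd\H{o}s and Sauer in 1975~\cite{E75}. Pyber~\cite{P85} proved that $O_k(n\log n)$ edges force a $k$-regular subgraph in an $n$-vertex graph. Pyber, R\"odl and Szemer\'edi~\cite{PRS95} constructed graphs with $\Omega(n\log\log n)$ edges that have no $k$-regular subgraph for any $k\ge3$. Janzer and Sudakov~\cite{JS23} closed the gap by showing that $O_k(n\log\log n)$ edges suffice, and the dependence on $k$ was then determined by Chakraborti, Janzer, Methuku and Montgomery~\cite{CJMM}.

The induced question appears in the same paper of Erd\H{o}s~\cite{E75}, who attributes it to Szemer\'edi. Let $F(n,k)$ be the maximum number of edges in an $n$-vertex graph with no induced $k$-regular subgraph. Erd\H{o}s observed that $F(n,3)=O(n^{5/3})$, as a denser graph contains $K_4$ or an induced $K_{3,3}$. More generally, $F(n,k)=O_k(n^{2-1/k})$ follows from the work of Loh, Tait, Timmons and Zhou~\cite{LTTZ18} on induced Tur\'an numbers. We are not aware of a better upper bound. The proofs for the Erd\H{o}s--Sauer problem delete edges in order to adjust degrees, and in Szemer\'edi's problem only vertices may be deleted.

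Our first main result determines the order of $F(n,k)$.
\begin{theorem}\label{th:main}
For every integer $k\ge3$ there exists a constant $C>0$ with the following property. For every $\Delta\ge3$, every graph with maximum degree at most $\Delta$ and average degree at least $C\log\log\Delta$ has an induced $k$-regular subgraph, which is either complete or bipartite. Consequently, $F(n,k)=\Theta_k(n\log\log n)$.
\end{theorem}
The lower bound on $F(n,k)$ is the construction of~\cite{PRS95} mentioned above. Our proof does not use the theorem of Janzer and Sudakov, and so it also gives a new proof of that theorem. Note further that, by Theorem~\ref{th:main}, every regular graph whose degree is large in terms of $k$ has an induced $k$-regular subgraph, regardless of its number of vertices. Our constant $C$ grows rapidly with $k$, and we do not determine the correct dependence.

Our starting point is the approach of Diskin, Krivelevich, Markbreit and Zhukovskii~\cite{DKMZ25} to long induced cycles in pseudo-random graphs (see also~\cite{DLKM26}). They pass to a \textit{site-percolated} subgraph, keeping each vertex with probability about the inverse of the degree. There, chords are rare enough to be discarded, and whatever is found is induced in the host graph as well. We apply this idea to an arbitrary graph. We percolate twice, at two different rates, and keep the stars whose leaves come from the first sample and whose centre comes from the second. This gives the following statement.
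\begin{theorem}\label{th:percolation}
For all integers $k\ge3$ and $D_0\ge1$ there exists a constant $C>0$ with the following property. Let $\Delta\ge3$, and let $G$ be a graph with maximum degree at most $\Delta$ and average degree at least $C\log\log\Delta$, containing neither $K_{k+1}$ nor an induced $K_{k,k}$. Then there are an integer $D\ge D_0$ and disjoint non-empty independent sets $A,B\subseteq V(G)$ such that every vertex of $B$ has exactly $k$ neighbours in $A$, every vertex of $A$ has at most $D$ neighbours in $B$, and $|B|\ge D^{1-1/k^2}|A|$.
\end{theorem}
Sampling a set and keeping the vertices with a prescribed number of sampled neighbours is a device that also appears in~\cite{KO04,KLST20}. We choose where to sample by splitting the degrees into doubly exponential ranges, as in~\cite{JS23}.

The neighbourhoods in $A$ of the vertices of $B$ form a $k$-uniform hypergraph. Deleting an edge of this hypergraph amounts to deleting a vertex of $G$, so edge deletions are now permitted. In~\cite{DKMZ25}, the search in the percolated graph is carried out by the Depth First Search algorithm. We replace it with the next result, in which repeated edges are allowed. An \textit{$r$-regular subhypergraph} is a non-empty collection of edges which covers every vertex either $0$ or $r$ times.
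\begin{theorem}\label{th:hypergraph}
For all integers $k\ge2$ and $r\ge3$ there exists $D_0$ such that, for every integer $D\ge D_0$, every $k$-uniform hypergraph with $N\ge1$ vertices, maximum degree at most $D$ and at least $D^{1-1/(kr)}N$ edges has an $r$-regular subhypergraph.
\end{theorem}
We look for $r$ matchings which cover the same vertex set and form a sunflower. This strategy is not ours; see~\cite{DH12} for two matchings, and~\cite{JS24,CJMM} for the use of sunflowers. However, the general sunflower bounds of~\cite{ALWZ21,BCW21} require $D$ to be at least logarithmic in $N$, and would only give a polylogarithmic version of Theorem~\ref{th:main}. To allow constant $D$, we prove a new sunflower bound. We say that $r$ distinct vectors in $[D]^m$ form an \textit{$r$-sunflower} if, in each coordinate, their entries are either all equal or pairwise distinct.
\begin{theorem}\label{th:vectors}
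Let $r\ge3$ and $D,m\ge1$ be integers. If $\mathcal A\subseteq[D]^m$ contains no $r$-sunflower, then
$$|\mathcal A|\le\left(2r^2D^{1-1/(r-1)}\right)^m.$$
\end{theorem}
For $r=3$, Naslund and Sawin~\cite{NS17} proved a bound of this form with $D^{2/3}$ in place of $D^{1/2}$. Like them, we use Tao's slice rank formulation~\cite{T16} of the polynomial method of Croot, Lev and Pach~\cite{CLP17} and of Ellenberg and Gijswijt~\cite{EG17}. The new point is that the function to which the method is applied may take arbitrary values on tuples with pairwise distinct entries. We exploit this freedom by interpolation.

\paragraph{Application}
Recall that $r$ distinct sets form an $r$-sunflower if all their pairwise intersections are equal. Erd\H{o}s and Szemer\'edi~\cite{ES78} conjectured that a family of subsets of $[n]$ with no $r$-sunflower has size $O(c_r^n)$, for some $c_r<2$. The case $r=3$ follows from~\cite{EG17} and a reduction of Alon, Shpilka and Umans~\cite{ASU13}, and was proved directly in~\cite{NS17}. For $r\ge4$, the best bound known to us is $2^{n-\Omega_r(n/\log n)}$, from~\cite{ALWZ21}. Theorem~\ref{th:vectors} gives the conjecture for all $r$.
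\begin{theorem}\label{th:sets}
Let $r\ge3$ and $\delta=\frac13(2r)^{2-2r}$. Every family of subsets of $[n]$ with no $r$-sunflower has at most $4\cdot2^{(1-\delta)n}$ members.
\end{theorem}

\paragraph{Structure of the paper}
Section~\ref{s:prelim} fixes notation and contains two lemmas, one quoted and one on counting stars. In Section~\ref{s:regular} we prove Theorem~\ref{th:percolation}, and combine it with Theorem~\ref{th:hypergraph} to obtain Theorem~\ref{th:main}. Section~\ref{s:hyper}, which is independent of Section~\ref{s:regular}, contains the proofs of Theorems~\ref{th:vectors} and~\ref{th:hypergraph}. Theorem~\ref{th:sets} is proved in Section~\ref{s:sets}.

\section{Preliminaries}\label{s:prelim}
We write $N(v)$ for the neighbourhood of a vertex $v$, and $d(v,Y)=|N(v)\cap Y|$. For a set $X$, we denote by $X_p$ a random subset containing each element independently with probability $p$. Logarithms are natural, and $[n]=\{1,\dots,n\}$.

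The following is the slice rank lemma.
\begin{lemma}[Tao~\cite{T16}]\label{l:slice}
Let $\mathcal A$ be a finite set, let $r\ge2$, and let $f\colon\mathcal A^r\to\mathbb Q$ be such that $f(a^1,\dots,a^r)\ne0$ if and only if $a^1=\dots=a^r$. Suppose that $f$ is a sum of $R$ functions, each of which is the product of a function of one of the $r$ arguments and a function of the other $r-1$ arguments. Then $R\ge|\mathcal A|$.
\end{lemma}

For the rest of this section and in Section~\ref{s:regular}, we fix $k\ge3$, and the constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $k$. By Ramsey's theorem, there is an integer $s=s(k)\ge k$ such that every graph on $s$ vertices has a clique of size $k+1$ or an independent set of size $k$. Let $G$ be a graph containing neither $K_{k+1}$ nor an induced $K_{k,k}$. Then every $s$ vertices of $G$ contain an independent set of size $k$. It follows that $G$ has no copy of $K_{s,s}$, induced or not.

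The next lemma finds many induced stars which lie in few triangles and few $4$-cycles. Its proof rests on the double counting of K\H{o}v\'ari, S\'os and Tur\'an~\cite{KST54}.
\begin{lemma}\label{l:stars}
There is a constant $C_1=C_1(k)$ such that the following holds for all sufficiently large $d$, all $M\ge d$ and all $\sigma\ge1$. Let $G$ be as above, and let $X$ be a set of vertices of degree at most $M$. Let $b$ be a vertex of degree at most $2d$ with $d(b,X)\ge\max\{s,d/\sigma\}$. Then there are at least $\frac12\left(\frac{d}{s\sigma}\right)^k$ independent sets $S\subseteq N(b)\cap X$ of size $k$ such that
\begin{equation}\label{eq:uw}
\begin{aligned}
u(b,S)&:=\sum_{a\in S}|N(a)\cap N(b)|\le C_1\sigma d^{1-1/s},\\
w(S)&:=\sum_{\{a,a'\}\subseteq S}|N(a)\cap N(a')|\le C_1\sigma^2Md^{-1/s}.
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Let $Y=N(b)$, $Y'=Y\cap X$ and $h=|Y'|$. Set $\tau=d^{1-1/s}\ge s$, and let $H$ be the set of vertices $v$ with $d(v,Y)>\tau$. As $G$ has no $K_{s,s}$,
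$$\sum_{v\in H}\left(\frac{d(v,Y)}s\right)^s\le\sum_{v\in V(G)}\binom{d(v,Y)}s\le s\binom{|Y|}s=O(d^s).$$
Therefore,
$$\sum_{v\in H}d(v,Y)=O(\tau^{1-s}d^s)=O(d^{2-1/s}),\qquad \sum_{v\in H}d(v,Y)^2=O(\tau^{2-s}d^s)=O(d^{3-2/s}).$$
The first estimate gives
$$\sum_{a\in Y'}|N(a)\cap N(b)|\le2d\tau+\sum_{v\in H}d(v,Y)=O(d^{2-1/s}).$$
Since $\sum_v d(v,Y')\le2dM$ and $M\ge d$, the second estimate gives
$$\sum_{\{a,a'\}\subseteq Y'}|N(a)\cap N(a')|=\sum_{v}\binom{d(v,Y')}2\le2dM\tau+\sum_{v\in H}d(v,Y)^2=O(Md^{2-1/s}).$$

Let $S$ be a uniformly random $k$-subset of $Y'$. By the last two displays and $h\ge d/\sigma$, we have $\mathbb E[u(b,S)]=O(\sigma d^{1-1/s})$ and $\mathbb E[w(S)]=O(\sigma^2Md^{-1/s})$. By Markov's inequality, if $C_1$ is large enough then \eqref{eq:uw} fails with probability at most $\frac12\binom sk^{-1}$. On the other hand, as $h\ge s$, we may generate $S$ by first choosing a random $s$-subset of $Y'$. This shows that $S$ is independent with probability at least $\binom sk^{-1}$. Hence the number of suitable sets is at least $\frac12\binom hk\big/\binom sk\ge\frac12(h/s)^k$.
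\end{proof}

\section{Existence of induced regular subgraphs}\label{s:regular}
We first carry out the percolation argument.

\begin{proof}[Proof of Theorem \ref{th:percolation}]
Passing to an induced subgraph of largest average degree, we may assume that $G$ has $n$ vertices and average degree $d\ge C\log\log\Delta$, and that no subgraph of $G$ has larger average degree. Since $\log\log\Delta\ge\log\log3>0$, by the choice of $C$ we may take $d$ to be large in terms of $k$ and $D_0$. The minimum degree of $G$ is at least $d/2$. Every subgraph of $G$ has a vertex of degree at most $d$, so we can fix an orientation of $G$ with all out-degrees at most $d$. Set
$$\gamma=\frac1{k^2},\qquad\epsilon=\frac{\gamma}{2ks(k+4)}.$$

\paragraph{Choosing a range of degrees.}
For $i\ge0$, let $M_i=d^{(1+\epsilon)^i}$ and $\sigma_i=M_i^\epsilon$. Let $t=\lceil\log\log\Delta/\log(1+\epsilon)\rceil$. Then $M_t\ge\Delta$, and $d\ge4st$ if $C$ is large enough. Also,
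$$\sum_{i\ge1}\frac1{\sigma_i}\le\sum_{i\ge1}d^{-\epsilon^2i}\le\frac14.$$
Let $X^1$ be the set of vertices of degree at most $M_1$, and for $2\le i\le t$ let $X^i$ be the set of vertices whose degree lies in $(M_{i-1},M_i]$. These sets partition $V(G)$, and $|X^i|\le dn/M_{i-1}\le\sigma_idn/M_i$ for every $i\in[t]$.

At least $n/2$ vertices have degree at most $2d$. Each such vertex $b$ satisfies $d(b,X^i)\ge\max\{s,d/\sigma_i\}$ for some $i$, since otherwise its degree would be less than $st+d/4\le d/2$. As $\sum_i n/\sigma_i\le n/4$, some index $i$ serves at least $n/\sigma_i$ of these vertices. Write $X=X^i$, $M=M_i\ge d$ and $\sigma=M^\epsilon$. We have found sets $X$ and $L$, not necessarily disjoint, such that
\begin{itemize}
\item $|X|\le\sigma dn/M$, and every vertex of $X$ has degree at most $M$;
\item $|L|\ge n/\sigma$, and every $b\in L$ has degree at most $2d$ and satisfies $d(b,X)\ge\max\{s,d/\sigma\}$.
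\end{itemize}

\paragraph{The two percolations.}
By a \textit{star} we mean a pair $(b,S)$, where $b\in L$ and $S\subseteq N(b)\cap X$ is an independent set of size $k$ satisfying \eqref{eq:uw}. We call $b$ its centre and the vertices of $S$ its leaves. Let $C_2=2^{k+1}+C_1$, and set
$$\eta=d^{-1/(ks)},\qquad p=\frac\eta d,\qquad q=\frac1{8C_2\sigma d\eta^k},\qquad D=\left\lceil\frac{k\sigma M}{d\eta}\right\rceil.$$
Note that $\eta^k=d^{-1/s}$ and $q\le1$. Since $M\ge d$,
\begin{equation}\label{eq:D}
D\ge\frac Md\cdot d^{1/(ks)}\ge M^{1/(ks)}\ge d^{1/(ks)}\ge D_0.
\end{equation}
Sample $X_p$ and $L_q$ independently. A star $(b,S)$ is \textit{open} if $b\in L_q$ and $S\subseteq X_p$, which happens with probability $qp^k$. An open star $(b,S)$ is \textit{clean} if
\begin{enumerate}
\item[(i)] $X_p\cap(N(b)\cup\{b\})=S$, and no vertex of $S$ has an out-neighbour in $X_p$;
\item[(ii)] no neighbour of $b$ is the centre of an open star;
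\item[(iii)] for every $a\in S$, the open stars having $a$ as a leaf have at most $D$ different centres.
\end{enumerate}
Fix a star $(b,S)$ and condition on it being open. We claim that it is clean with probability at least $1/2$.

As $S$ is independent, (i) only requires that certain vertices outside $S$, at most $(k+3)d$ in number, avoid $X_p$. So (i) fails with probability at most $(k+3)\eta\le1/4$.

For (ii), consider $b'\in N(b)\cap L$. If $b'$ has no neighbour in $S$, then each of the at most $(2d)^k$ stars centred at $b'$ is open with probability $qp^k$. There are at most $u(b,S)$ remaining vertices $b'$, and each of them lies in $L_q$ with probability $q$. By \eqref{eq:uw}, condition (ii) fails with probability at most
$$2d\cdot q(2\eta)^k+q\cdot C_1\sigma d\eta^k\le qC_2\sigma d\eta^k=\frac18.$$

For (iii), let $Z$ count the pairs $(a,b')$ such that $a\in S$, $b'\ne b$, and some open star with centre $b'$ has $a$ as a leaf. There are at most $kM$ pairs with $b'\in L$ in which $a$ is the only neighbour of $b'$ in $S$. Each of them is counted with probability at most $(2d)^{k-1}qp^{k-1}=q(2\eta)^{k-1}$. There are at most $2w(S)$ pairs in which $b'$ is adjacent to $a$ and to another vertex of $S$, and each of them is counted with probability at most $q$. Thus, by \eqref{eq:uw},
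$$\mathbb E[Z]\le kMq(2\eta)^{k-1}+2qC_1\sigma^2M\eta^k\le kqC_2\sigma^2M\eta^{k-1}=\frac{k\sigma M}{8d\eta}\le\frac D8.$$
If (iii) fails then $Z\ge D$, and this has probability at most $1/8$. The claim follows.

\paragraph{Collecting the clean stars.}
Let $Q$ be the number of clean stars. By the claim and Lemma~\ref{l:stars},
$$\mathbb E[Q]\ge\frac12qp^k\cdot\frac n\sigma\cdot\frac12\left(\frac d{s\sigma}\right)^k=\Omega\left(\frac n{\sigma^{k+2}d}\right).$$
On the other hand,
$$D\cdot\mathbb E|X_p|\le\frac{2k\sigma M}{d\eta}\cdot\frac{\sigma\eta n}M=\frac{2k\sigma^2n}d.$$
By \eqref{eq:D} and the choice of $\epsilon$, we have $\sigma^{k+4}=M^{\gamma/(2ks)}\le D^{\gamma/2}$. Since $D\ge d^{1/(ks)}$ is large,
$$\mathbb E[Q]=\Omega\left(D^{1-\gamma/2}\right)\mathbb E|X_p|>D^{1-\gamma}\,\mathbb E|X_p|.$$
Fix an outcome with $Q>D^{1-\gamma}|X_p|$. In particular, $Q\ge1$.

Let $B$ be the set of centres and $A\subseteq X_p$ the set of leaves of the clean stars. By (i), the sets $A$ and $B$ are disjoint, and the neighbours in $A$ of the centre of a clean star are exactly its $k$ leaves. Hence distinct clean stars have distinct centres, and $|B|=Q\ge D^{1-\gamma}|A|$. An edge inside $A$ would be oriented from a leaf of a clean star to a vertex of $X_p$, so $A$ is independent by (i). The set $B$ is independent by (ii). Finally, every vertex of $A$ has at most $D$ neighbours in $B$ by (iii).
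\end{proof}

Theorem~\ref{th:main} now follows quickly.
\begin{proof}[Proof of Theorem \ref{th:main}]
Let $D_0$ be given by Theorem~\ref{th:hypergraph} with $r=k$, and let $C$ be given by Theorem~\ref{th:percolation}. Let $G$ be a graph as in the statement. Both $K_{k+1}$ and $K_{k,k}$ are $k$-regular, so we may assume that neither is an induced subgraph of $G$. Take $D$, $A$ and $B$ from Theorem~\ref{th:percolation}.

Consider the hypergraph on $A$ which has one edge $N(b)\cap A$ for each $b\in B$. It is $k$-uniform, has maximum degree at most $D$, and has at least $D^{1-1/k^2}|A|$ edges. By Theorem~\ref{th:hypergraph}, there is a non-empty set $B'\subseteq B$ such that $d(a,B')\in\{0,k\}$ for every $a\in A$. Let $A'=\{a\in A\colon d(a,B')=k\}$. The $k$ neighbours in $A$ of any vertex of $B'$ all lie in $A'$, and both $A'$ and $B'$ are independent. Hence $G[A'\cup B']$ is bipartite and $k$-regular.

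Taking $\Delta=n$ gives $F(n,k)=O(n\log\log n)$. The matching lower bound holds since the graphs of~\cite{PRS95} have no $k$-regular subgraph at all.
\end{proof}

\section{Sunflowers and regular subhypergraphs}\label{s:hyper}
The proof of Theorem~\ref{th:vectors} is based on the following construction.
\begin{lemma}\label{l:tensor}
For every $r\ge3$ there are functions $S_1,\dots,S_{r-1}\colon\mathbb Q^r\to\mathbb Q$ with the following properties.
\begin{enumerate}
\item[(a)] When all variables other than $x_j$ are fixed, $S_j(x_1,\dots,x_r)$ is a polynomial in $x_j$ of degree at most $j-1$.
\item[(b)] The function $T=\sum_{j=1}^{r-1}(-1)^{j-1}S_j$ equals $1$ if $x_1=\dots=x_r$. It vanishes unless $x_1,\dots,x_r$ are all equal or pairwise distinct.
\end{enumerate}
\end{lemma}
\begin{proof}
For $0\le j\le r-1$, let
$$W_j=\prod_{1\le a<b\le j}\frac{x_b-x_a}{x_r-x_a},$$
so that $W_0=W_1=1$. For $0\le j\le r-1$ and $1\le j\le r-1$, respectively, define
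\begin{align*}
P_j&=\begin{cases}W_j&\text{if $x_1,\dots,x_j,x_r$ are pairwise distinct and $x_{j+1}=\dots=x_r$,}\\0&\text{otherwise,}\end{cases}\\
S_j&=\begin{cases}W_j&\text{if $x_1,\dots,x_{j-1},x_r$ are pairwise distinct and $x_{j+1}=\dots=x_r$,}\\0&\text{otherwise.}\end{cases}
\end{align*}
The denominators in $W_j$ involve only $x_1,\dots,x_{j-1}$ and $x_r$, so these functions are well defined. The condition in the definition of $S_j$ does not involve $x_j$, and
\begin{equation}\label{eq:W}
W_j=W_{j-1}\prod_{a=1}^{j-1}\frac{x_j-x_a}{x_r-x_a},
\end{equation}
where $W_{j-1}$ does not involve $x_j$. This proves (a).

We claim that $S_j=P_{j-1}+P_j$. If the condition in the definition of $S_j$ fails, then all three functions vanish. Suppose that it holds. There are three cases.
\begin{itemize}
\item If $x_j=x_r$, then $P_j=0$, and $S_j=W_{j-1}=P_{j-1}$ by \eqref{eq:W}.
\item If $x_j\in\{x_1,\dots,x_{j-1}\}$, then $P_{j-1}=P_j=0$, and $S_j=0$ by \eqref{eq:W}.
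\item Otherwise, $P_{j-1}=0$ and $S_j=W_j=P_j$.
\end{itemize}
Thus the sum defining $T$ telescopes to $T=P_0+(-1)^rP_{r-1}$. Here $P_0$ is the indicator of $x_1=\dots=x_r$, and $P_{r-1}$ vanishes unless $x_1,\dots,x_r$ are pairwise distinct. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:vectors}]
With $T$ as in Lemma~\ref{l:tensor}, define $f\colon\mathcal A^r\to\mathbb Q$ by
$$f(a^1,\dots,a^r)=\prod_{i=1}^mT(a^1_i,\dots,a^r_i).$$
If $a^1=\dots=a^r$, then $f=1$. Conversely, suppose that $f(a^1,\dots,a^r)\ne0$. In each coordinate, the entries are then all equal or pairwise distinct. If the second option occurred in some coordinate, the vectors would be distinct and would form an $r$-sunflower. Hence $a^1=\dots=a^r$, and Lemma~\ref{l:slice} applies to $f$.

Expanding the product, we write $f$ as a signed sum, over all maps $\pi\colon[m]\to[r-1]$, of the terms
$$f_\pi=\prod_{i=1}^mS_{\pi(i)}(a^1_i,\dots,a^r_i).$$
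Let $\ell=\lceil m/(r-1)\rceil$. For each $\pi$, choose $j\in[r-1]$ and a set $J\subseteq\pi^{-1}(j)$ of size $\ell$. Fix all arguments of $f_\pi$ except $a^j$. By Lemma~\ref{l:tensor}(a), the factor of $f_\pi$ indexed by $i\in J$ is a polynomial in $a^j_i$ of degree at most $r-2$. The remaining factors depend on $a^j$ only through its coordinates outside $J$. So $f_\pi$ is a linear combination of the functions
$$\prod_{i\in J}(a^j_i)^{e_i}\cdot\prod_{i\notin J}\mathbf 1[a^j_i=z_i],\qquad e\in\{0,\dots,r-2\}^J,\quad z\in[D]^{[m]\setminus J},$$
with coefficients that depend only on the other $r-1$ arguments. Collecting the terms with the same $(j,J,e,z)$, we obtain a decomposition of $f$ as in Lemma~\ref{l:slice}. Therefore,
\[|\mathcal A|\le(r-1)\binom m\ell(r-1)^\ell D^{m-\ell}\le\left(2r^2D^{1-1/(r-1)}\right)^m.\qedhere\]
\end{proof}

We now apply this bound to the matchings of a hypergraph.
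\begin{proof}[Proof of Theorem \ref{th:hypergraph}]
Let $E\ge D^{1-1/(kr)}N$ be the number of edges, where repeated edges are regarded as distinct. Set $m=\lceil E/(2kD)\rceil$. Any $m-1$ edges meet at most $(m-1)kD<E/2$ edges. Choosing disjoint edges one at a time, we see that the number of matchings with $m$ edges is at least $(E/2)^m/m!\ge(E/(2m))^m$.

Choose one vertex in each edge, and call it the \textit{root} of that edge. The \textit{type} of a matching is the pair $(I,U)$, where $I$ is the set of roots of its edges and $U$ is the set of vertices it covers. The number of types of matchings with $m$ edges is at most $\binom Nm\binom N{(k-1)m}\le(eN/m)^{km}$. Hence some type $(I,U)$ is shared by at least $\kappa^m$ such matchings, where
$$\kappa=\frac E{2m}\left(\frac m{eN}\right)^k\ge\frac{E^k}{2(2kD)^{k-1}(eN)^k}\ge\frac{(E/N)^k}{(6k)^kD^{k-1}}\ge\frac{D^{1-1/r}}{(6k)^k}.$$
If $D_0$ is large enough, then $\kappa>2r^2D^{1-1/(r-1)}$.

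For each $v\in I$, label the edges rooted at $v$ with distinct elements of $[D]$. A matching of type $(I,U)$ has exactly one edge rooted at each $v\in I$, so it is encoded injectively by a vector in $[D]^I$. By Theorem~\ref{th:vectors}, there are $r$ distinct matchings of this type whose vectors form an $r$-sunflower. Thus, for every $v\in I$, their edges rooted at $v$ are either all the same or pairwise distinct.

Remove the edges which belong to all $r$ matchings, and let $U_0$ be the set of vertices covered by these edges. We are left with $r$ non-empty matchings which pairwise share no edge, and each of which covers exactly $U\setminus U_0$. Their union is an $r$-regular subhypergraph.
\end{proof}

\section{Sunflowers in set systems}\label{s:sets}
We pass from vectors to sets by an averaging argument, in the spirit of the reductions in~\cite{ASU13}.
\begin{proof}[Proof of Theorem \ref{th:sets}]
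Let $D=(2r)^{2r-2}$, so that $\delta=1/(3D)$ and $2r^2D^{1-1/(r-1)}=D/2$. Let $m=\lfloor\delta n\rfloor$. We may assume that $m\ge1$, as otherwise the bound exceeds $2^n$. Let $\mathcal F$ be a family of subsets of $[n]$ with no $r$-sunflower, and let $\mathcal F_j$ consist of its members of size $j$.

Suppose that $n/3\le j\le2n/3$. Then $j\ge m$ and $j-m+mD\le n$. Choose uniformly at random a set $K\subseteq[n]$ of size $j-m$, together with an injection $\phi\colon[m]\times[D]\to[n]\setminus K$. For $x\in[D]^m$, let
$$S(x)=K\cup\{\phi(i,x_i)\colon i\in[m]\}.$$
The map $x\mapsto S(x)$ sends $r$-sunflowers of vectors to $r$-sunflowers of sets. By Theorem~\ref{th:vectors}, at most $(D/2)^m$ vectors $x$ satisfy $S(x)\in\mathcal F$. For each fixed $x$, the set $S(x)$ is uniformly distributed among the $j$-subsets of $[n]$. Taking expectations gives $|\mathcal F_j|\le2^{-m}\binom nj$.

By Hoeffding's inequality, at most $2e^{-n/18}2^n$ subsets of $[n]$ have size outside $[n/3,2n/3]$. Altogether,
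\[|\mathcal F|\le\left(2^{-m}+2e^{-n/18}\right)2^n\le4\cdot2^{(1-\delta)n}.\qedhere\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{ASU13} N. Alon, A. Shpilka, and C. Umans. On sunflowers and matrix multiplication. \textit{Comput. Complexity}, 22:219--243, 2013.
\bibitem{ALWZ21} R. Alweiss, S. Lovett, K. Wu, and J. Zhang. Improved bounds for the sunflower lemma. \textit{Ann. of Math.}, 194:795--815, 2021.
\bibitem{BCW21} T. Bell, S. Chueluecha, and L. Warnke. Note on sunflowers. \textit{Discrete Math.}, 344:112367, 2021.
\bibitem{CJMM} D. Chakraborti, O. Janzer, A. Methuku, and R. Montgomery. Regular subgraphs at every density. arXiv:2411.11785, 2024.
\bibitem{CLP17} E. Croot, V. F. Lev, and P. P. Pach. Progression-free sets in $\mathbb Z_4^n$ are exponentially small. \textit{Ann. of Math.}, 185:331--337, 2017.
\bibitem{DH12} D. Dellamonica, P. Haxell, T. {\L}uczak, D. Mubayi, B. Nagle, Y. Person, V. R\"odl, M. Schacht, and J. Verstra\"ete. On even-degree subgraphs of linear hypergraphs. \textit{Combin. Probab. Comput.}, 21:113--127, 2012.
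\bibitem{DKMZ25} S. Diskin, M. Krivelevich, I. Markbreit, and M. Zhukovskii. A large hole in pseudo-random graphs. arXiv:2505.23384, 2025.
\bibitem{DLKM26} S. Diskin, L. Lichev, M. Krivelevich, and I. Markbreit. Long induced cycles in pseudorandom graphs. arXiv:2609.06176, 2026.
\bibitem{EG17} J. S. Ellenberg and D. Gijswijt. On large subsets of $\mathbb F_q^n$ with no three-term arithmetic progression. \textit{Ann. of Math.}, 185:339--343, 2017.
\bibitem{E75} P. Erd\H{o}s. Some recent progress on extremal problems in graph theory. \textit{Congr. Numer.}, 14:3--14, 1975.
\bibitem{ES78} P. Erd\H{o}s and E. Szemer\'edi. Combinatorial properties of systems of sets. \textit{J. Combin. Theory Ser. A}, 24:308--313, 1978.
\bibitem{JS23} O. Janzer and B. Sudakov. Resolution of the Erd\H{o}s--Sauer problem on regular subgraphs. \textit{Forum Math. Pi}, 11:e19, 2023.
\bibitem{JS24} O. Janzer and B. Sudakov. Regular subgraphs of linear hypergraphs. \textit{Int. Math. Res. Not.}, 2024.
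\bibitem{KST54} T. K\H{o}v\'ari, V. T. S\'os, and P. Tur\'an. On a problem of K. Zarankiewicz. \textit{Colloq. Math.}, 3:50--57, 1954.
\bibitem{KO04} D. K\"uhn and D. Osthus. Induced subdivisions in $K_{s,s}$-free graphs of large average degree. \textit{Combinatorica}, 24:287--304, 2004.
\bibitem{KLST20} M. Kwan, S. Letzter, B. Sudakov, and T. Tran. Dense induced bipartite subgraphs in triangle-free graphs. \textit{Combinatorica}, 40:283--305, 2020.
\bibitem{LTTZ18} P.-S. Loh, M. Tait, C. Timmons, and R. M. Zhou. Induced Tur\'an numbers. \textit{Combin. Probab. Comput.}, 27:274--288, 2018.
\bibitem{NS17} E. Naslund and W. Sawin. Upper bounds for sunflower-free sets. \textit{Forum Math. Sigma}, 5:e15, 2017.
\bibitem{P85} L.Pyber. Regular subgraphs of dense graphs. \textit{Combinatorica}, 5:347--349, 1985.
\bibitem{PRS95} L. Pyber, V. R\"odl, and E. Szemer\'edi. Dense graphs without 3-regular subgraphs. \textit{J. Combin. Theory Ser. B}, 63:41--54, 1995.
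\bibitem{T16} T. Tao. A symmetric formulation of the Croot--Lev--Pach--Ellenberg--Gijswijt capset bound. \textit{What's new} (blog), May 2016.
\end{thebibliography}\end{document}
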